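# KNOTS WITH GORDIAN DISTANCE ONE

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give an algorithm that decides whether two knots in the 3-sphere differ by a single crossing change. No hypothesis is placed on either knot. We also prove that, up to symmetry, only finitely many crossing changes turn one given knot into another, and the algorithm finds all of them. In particular, it decides whether a knot has unknotting number one, and whether it admits a cosmetic crossing change.

## 1. Introduction

The *Gordian distance* between two knots in $S^3$ is the smallest number of crossing changes that convert one into the other, where the knot may be redrawn freely between changes. The distance from a knot to the unknot is its unknotting number. Upper bounds can be certified by drawing diagrams. Lower bounds are much harder, because nothing in the definition limits the complexity of the diagrams that might be needed. This difficulty is already present for a single crossing change.

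Distance one is understood in some special situations. These include pairs of two-bridge knots [8, 37], unknotting changes of genus one knots [7], alternating knots with unknotting number one [26], and certain pairs of fibred links [5]. The closest general result is due to Lackenby [23]. His algorithm finds all the crossing changes that split a link, provided that the link is hyperbolic and 2-string prime and, if it has two components, that their linking number is zero. His method does not apply to knots, and he left open the decidability of unknotting number one. We solve the distance one problem for an arbitrary pair of knots.

**Theorem 1.1.** *There is an algorithm that takes diagrams of knots $K$ and $K'$ in $S^3$ and decides whether some crossing change turns $K$ into $K'$.*

The algorithm lists the crossing changes. A *crossing disc* for $K$ is an embedded disc $D$ meeting $K$ transversely in two points of opposite sign. Its boundary $C$ is a *crossing circle*, and a crossing change is $\pm1$ surgery on such a circle. It is *nugatory* if $C$ bounds a disc disjoint from $K$. We call two crossing changes *equivalent* if they have the same surgery coefficient and an orientation-preserving homeomorphism of $(S^3,K)$ takes one circle to the other.

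**Theorem 1.2.** *For any knots $K$ and $K'$, only finitely many equivalence classes of crossing changes turn $K$ into $K'$. There is an algorithm that finds a representative of each class.*

When $K$ is hyperbolic, its symmetry group is finite, and so the crossing circles fall into finitely many isotopy classes. Taking $K'$ to be the unknot answers the question in [23].

One may also take $K'=K$. A non-nugatory crossing change that preserves the oriented knot type is *cosmetic*, and it is conjectured that there are none. This is known for fibred knots [19], and a recent preprint [24] treats knots whose branched double cover is an L-space. Theorem 1.2 gives the following for all knots.

**Corollary 1.3.** *A knot has only finitely many cosmetic crossing changes up to equivalence, and there is an algorithm to decide whether it has any.*

The method of [23] depends on the fact that splitting a link is a drastic degeneration, which sutured manifold theory can detect. No such degeneration need occur between two general knots. Even a drop in genus does not give finiteness: the fibre surfaces of most torus knots contain infinitely many Hopf bands [27]. Moreover, the analogue of Theorem 1.2 for integral Dehn surgery is false [28].

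We argue as follows. Both knot exteriors are Dehn fillings of the exterior $X$ of $K\cup C$. The crossing change can be made along a minimal genus Seifert surface for one of the knots, so $X$ is assembled from known pieces by an unknown gluing map. If the gluing has small distance in the curve graph, we can cut $X$ along simpler surfaces instead. If the distance is large, $X$ contains a long product region. This region must collapse in both fillings, since we know both knots. We show that a collapse requires new annuli. Once suitable curves have been drilled out, these annuli are homologically non-trivial, and a theorem of Taylor [33, 34] prevents them from appearing in both fillings.

Section 2 reduces to the case where $X$ is hyperbolic. Section 3 gives computable geometric estimates that are independent of the gluing map, and Section 4 applies them to Dehn filling. Sections 5 and 6 compare the two fillings. Section 7 contains the main induction, and Section 8 completes the algorithm. We make no claim about its running time, or about Gordian distances greater than one.

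## 2. The general set-up

Fix $K$ and $K'$. A nugatory crossing circle is unique up to isotopy, so let $C$ be an unknown non-nugatory crossing circle that turns $K$ into $K'$. We write $D$ both for its crossing disc and for the resulting pair of pants in the exterior of $K\cup C$. This exterior is irreducible and $D$ is incompressible in it. Its boundary tori are $T_K$ and $T_C$.

We call an object associated with $C$ *bounded* if a finite list containing it can be computed from $K$ and $K'$ alone. For a 3-manifold, possibly with marked curves or surfaces, the list consists of triangulated *models*, and the manifold is homeomorphic to one of them. When a statement has several alternatives, all the lists are computed in advance, and the alternative that holds may depend on $C$. Our goal is to show that the link $K\cup C$ is bounded.

We use standard algorithms for the following tasks:

- finding prime decompositions, JSJ decompositions and characteristic submanifolds [17, 25];
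- recognising $S^3$ and deciding equivalence of knots [25];
- finding hyperbolic structures [20];
- computing the Thurston norm [36];
- listing the essential surfaces of given Euler characteristic in a hyperbolic manifold [25, Section 6.3].

Lists may have spurious entries. We discard any model that these algorithms show to violate a hypothesis.

A *link exterior* always means the exterior of a link in $S^3$. Its tori are separating, and its Seifert fibred JSJ pieces have planar base.

**Lemma 2.1.** *Let $Y$ be an irreducible link exterior, where the link consists of a knot, a non-nugatory crossing circle, and possibly further components disjoint from the crossing disc $D$. After an isotopy, $D$ consists of a pair of pants in a hyperbolic JSJ piece and at most three annuli. Each annulus is vertical in a Seifert piece that meets $T_K$ or $T_C$.*

*Proof.* Minimise the intersection of $D$ with the JSJ tori. All intersection curves are peripheral in $D$. The annular pieces of $D$ are vertical in Seifert pieces. No two are consecutive, because adjacent Seifert pieces have different fibres. The two meridional ends of $D$ leave the central piece through the same torus, with opposite orientations. This is impossible for a connected horizontal surface in a Seifert space with planar base. So the central piece is hyperbolic. $\square$

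**Proposition 2.2.** *To bound $K\cup C$, it suffices to treat the case where $D$ lies in a hyperbolic JSJ piece of its exterior.*

*Proof.* Suppose that a meridional end of $D$ contains one of the annuli of Lemma 2.1. The Seifert piece then contains an essential vertical annulus that misses $D$ and has both boundary curves on $T_K$. This gives a ball, disjoint from $D$, that meets $K$ in a knotted arc. So the crossing change comes from one between knots $K_1$ and $K_1'$, by adding the same connected summand to both. There are finitely many ways to remove a common summand from $K$ and $K'$, and we induct on the number of prime summands.

Suppose instead that $D$ meets the JSJ tori in a single curve, parallel to $C$ and lying on a torus $T$. Then $T$ bounds a solid torus $W\supset K$ with this curve as meridian. Since $C$ is not nugatory, $T$ is incompressible in $W-K$. If $S^3-W$ were a solid torus, then $C$ would be its core and $T$ would be boundary parallel. Hence $T$ is incompressible in the exterior of $K$. Incompressible tori in a knot exterior are boundary parallel, JSJ tori, or vertical in Seifert pieces, and so they are bounded up to homeomorphisms of $(S^3,K)$. The torus determines $C$. $\square$

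Let $X$ be the hyperbolic piece containing $D$. The rest of the link exterior is a union of non-trivial knot exteriors, which we call *companions*. Replace each companion by a solid torus whose meridian is the companion's longitude. The result is again $S^3$ (see [6]). So $X$ is the exterior of a link $K_0\cup C\cup J$, and $D$ is a crossing disc for $K_0$ that misses $J$.

Let $m$ be the meridian on $T_K$. Let $\mu$ and $\sigma$ be the slopes on $T_C$ that give $K$ and $K'$. Let $\phi\in H^1(X)$ be linking number with $K_0$. It vanishes on $T_C$, so it extends over both fillings $X(\mu)$ and $X(\sigma)$.

Let $\mathcal M$ consist of the connected submanifolds of the exteriors of $K$ and $K'$ that contain $T_K$ and are bounded by incompressible tori. We mark each by $m$. Up to homeomorphism, $\mathcal M$ is finite and computable. Since the companions have incompressible boundary:

$$\text{if $X(\mu)$ or $X(\sigma)$ has incompressible boundary, then it belongs to $\mathcal M$.}\tag{2.1}$$

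The next lemma follows Scharlemann and Thompson [31].

**Lemma 2.3.** *After possibly exchanging $K$ and $K'$, the manifold $M=X(\mu)$ belongs to $\mathcal M$ and contains a connected norm-minimising surface $F$ dual to $\phi$, such that $\chi(F)<0$, $F$ misses $C$, and $F\cap D$ is one arc. The pair $(M,F)$ is bounded.*

*Proof.* Choose a norm-minimising surface $F$ in $X$ dual to $\phi$, with no closed components and with coherently oriented boundary on each torus. It misses $T_C$, meets $T_K$ in one curve, and otherwise has boundary consisting of meridians of $J$. These meridians are independent in homology, so $F$ is connected. Also $\chi(F)<0$, because $X$ is hyperbolic.

Gabai [14, Theorem 1.8 and Corollary 2.4] showed that, with at most one exception, every filling of a torus disjoint from such a surface is irreducible and leaves the surface norm-minimising. We may assume that $\mu$ is not the exception. Then $M$ is irreducible and is not a solid torus, so $M\in\mathcal M$.

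After an isotopy, $F\cap D$ is an arc together with curves parallel to $C$. Remove these curves, outermost first, by pushing $F$ across $C$. This is an isotopy in $M$.

To bound $F$, put it in minimal position with the JSJ tori of $M$. The Thurston norm is additive over the pieces [9], so $F$ meets each piece in a norm-minimising surface of known Euler characteristic. In a hyperbolic piece, these surfaces can be listed. In a Seifert piece, either the surface is horizontal and determined by $\phi$, or it consists of vertical annuli. Each boundary curve of such an annulus lies on $\partial M$ or on a piece of $F$ with negative Euler characteristic. So the number of annuli is bounded, and they can be listed up to homeomorphisms of the piece that fix its boundary. Finally, the pieces of $F$ can be matched in finitely many ways, up to Dehn twists in the JSJ tori. $\square$

## 3. Blocks and their hyperbolic geometry

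A *cutting surface* in a link exterior $Y$ is a properly embedded oriented surface $V$, each component of which has non-empty boundary, has negative Euler characteristic, and is not a pair of pants. Cutting along $V$ gives the *block* $B$, which may be disconnected. The two copies in $\partial B$ of each component of $V$ are *sides*. The block records its sides, but not how they are glued.

A *curve* on one of these surfaces will be simple, essential and non-peripheral. Two curves are adjacent in the *curve graph* if they meet at most twice. On each side of each model block we fix a *base curve*. Once $B$ is identified with a model, a component $V_i$ of $V$ inherits two base curves. Their distance in the curve graph is denoted $d(V_i)$.

Suppose that $Y$ is irreducible and $V$ is incompressible. Consider the characteristic submanifold [16, 18] of $B$, relative to the boundaries of the sides. We call its intersection with the sides the *window*. If an essential singular annulus runs from a side to a side, or from a side to $\partial Y$, then its ends in the sides are homotopic into the window.

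A side $U$ is *full* if it lies in the window. Then $U$ is either the horizontal boundary of a twisted $I$-bundle, or one end of a product whose other end is a subsurface of another side. In the latter case we say that $U$ is *parallel* to that subsurface.

If $U$ is not full, let $a_U$ be a non-peripheral boundary curve of the window in $U$. If there is no such curve, let $a_U$ be any curve in $U$. In both cases, no loop in the window crosses $a_U$ essentially.

The *normalised length* $L(s)$ of a slope on a cusp of a hyperbolic manifold is its Euclidean length divided by the square root of the area of the torus. Writing $\Delta$ for intersection number, we have

$$L(s)L(s')\geq\Delta(s,s').\tag{3.1}$$

A maximal cusp torus has area greater than $1$. On it, the boundary slope of an essential surface $S$ has length at most $6|\chi(S)|$ [1, 22].

**Proposition 3.1.** *Let $Y$ be a disjoint union of hyperbolic link exteriors, and let $V$ be an incompressible cutting surface that meets every component and has no full side. Suppose we are given a model for the block $B$ and a number $\ell$. Let $T$ be any torus component of $\partial B$.*

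(i) *If no essential annulus joins $T$ to a side, one can compute a finite set of slopes on $T$ containing all those with $L(s)<\ell$.*

(ii) *If an essential annulus joins a slope $\lambda$ on $T$ to a side, then $L(s)\geq\Delta(s,\lambda)/(6|\chi(V)|)$ for every slope $s$ on $T$.*

(iii) *One can compute $R$ such that, if $d(V_i)\geq R$, then each boundary slope of $V_i$ has normalised length at most $1/\ell$.*

The point is that these estimates do not depend on the gluing. Related results on complicated gluings appear in [4] and [10]. We need computable forms of two compactness theorems of Thurston [35]. In both, $Y$ and $V$ are as in Proposition 3.1.

**Lemma 3.2.** *The translation length in $Y$ of the core of any frontier annulus of the characteristic submanifold is at most a computable function of $\chi(V)$.*

*Proof.* We may assume that the core is loxodromic and is longer than the Margulis constant. The annulus then joins curves $\gamma\subset U$ and $\gamma'\subset U'$ on sides. Lift it to the universal cover, where it joins distinct lifts $\tilde U$ and $\tilde U'$, with stabilisers $\Gamma$ and $\Gamma'$. Choose pleated maps of $U$ and $U'$ realising $\gamma$ and $\gamma'$. Parametrise the lifted geodesics so that $\tilde\gamma(t)$ and $\tilde\gamma'(t)$ have the same image $x(t)\in\mathbb H^3$.

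Through a point in the thick part of a hyperbolic surface there are two loops of controlled length that generate a free group. So there is a computable $\epsilon>0$ such that only points in the thin parts of $U$ and $U'$ map to the $\epsilon$-thin part of $Y$.

Suppose that $x(t)$ is $\epsilon$-thin. Since $\gamma$ is simple, it then crosses a thin collar of $U$. We obtain an element $c\in\Gamma$ whose axis crosses $\tilde\gamma$, and a non-trivial $c'\in\Gamma'$ commuting with $c$. If $c'\in\Gamma$, then $c'$ has the same axis in $\tilde U$ as $c$, and it stabilises both $\tilde U$ and $\tilde U'$. Otherwise $c$ stabilises both $\tilde U$ and $c'\tilde U$. Either way, a loop in the window crosses $\gamma$, which is impossible. So $x(t)$, $\gamma(t)$ and $\gamma'(t)$ are always $\epsilon$-thick.

Cover the $\epsilon$-thick parts of $U$ and $U'$ by a controlled number of sets of diameter $\delta$, where $\delta$ is a small fixed multiple of $\epsilon$. If $\gamma$ is long enough, there are three times $t_1,t_2,t_3$, at least $1$ apart around $\gamma$, at which the pair $(\gamma(t),\gamma'(t))$ lies in the same pair of sets. For $j=2,3$, choose $g_j\in\Gamma$ taking $\tilde\gamma(t_j)$ to within $\delta$ of $\tilde\gamma(t_1)$, and choose $g_j'\in\Gamma'$ similarly. Then $g_j^{-1}g_j'$ moves $x(t_j)$ by at most $2\delta$. Hence $g_j=g_j'\in\Gamma\cap\Gamma'$.

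The three disjoint geodesics $\tilde\gamma$, $g_2\tilde\gamma$ and $g_3\tilde\gamma$ pass within $\delta$ of a point, so one separates the other two. Their stabilisers lie in $\Gamma\cap\Gamma'$. This group therefore contains an element whose axis crosses the middle geodesic. Again a loop in the window crosses $\gamma$, a contradiction. $\square$

**Lemma 3.3.** *Let $G$ be a component of the complement of the characteristic submanifold, with non-abelian fundamental group. Given generators for $\pi_1G$, one can compute from $B$ a number $n$ such that they all move some point of $\mathbb H^3$ by at most $n$.*

*Proof.* Call the subgroups coming from the frontier of $G$ and from $\partial Y$ *peripheral*. The group $\pi_1G$ has no splitting over an abelian subgroup, including the trivial one, in which the peripheral subgroups are elliptic. Such a splitting would give an essential disc, annulus or torus in $G$ disjoint from its frontier.

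Let $\mathcal R_n$ be the set of homomorphisms $\pi_1G\to\mathrm{PSL}(2,\mathbb C)$ with two properties:

- the traces of the peripheral generators obey the bound supplied by Lemma 3.2;
- Jørgensen's inequality $|\mathrm{tr}^2g-4|+|\mathrm{tr}[g,h]-2|\geq1$ holds for all words $g,h$ of length at most $n$ that do not commute in $\pi_1G$.

This set is semi-algebraic and contains the holonomy from $Y$. By Tarski's theorem [32], we can decide whether every member of $\mathcal R_n$ has a point $x$ with $\cosh d(x,gx)\leq n$ for each generator $g$. It suffices to show that this holds for some $n$.

If it does not, rescale a sequence of counterexamples as in [2, 29]. The limit is an action on an $\mathbb R$-tree with no global fixed point, in which the peripheral subgroups are elliptic. Suppose that $g$ and $h$ fix an arc. Near the middle of the corresponding long segments in $\mathbb H^3$, they are approximated by screw motions with a common axis. After conjugating the midpoints to a fixed point, the images of $[g,h]$ therefore tend to the identity. By Jørgensen's inequality, any two such commutators commute in $\pi_1G$.

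So arc stabilisers are solvable. They are therefore abelian of rank at most two, and the action is stable. The relative form of Rips' theorem [3, Theorem 9.6] now gives a splitting, relative to the peripheral subgroups, over a cyclic extension of a subgroup that fixes an arc. This edge group is solvable and hence abelian, which is a contradiction. $\square$

*Proof of Proposition 3.1.* (i) The group $\pi_1T$ lies in one of the groups $\pi_1G$. So a basis for $\pi_1T$, and some element outside $\pi_1T$, move a point $x$ a controlled distance. The latter element limits the depth of $x$ in the maximal horoball. Hence the basis has controlled length on the maximal cusp. Now use (3.1).

(ii) Cut $V$ along the end of the annulus and attach two copies of the annulus. This gives an essential surface with boundary slope $\lambda$. So $L(\lambda)\leq6|\chi(V)|$, and (3.1) applies.

(iii) Let $U$ and $U'$ be the sides of $V_i$. By Lemmas 3.2 and 3.3, $a_U$ and $a_{U'}$ have controlled translation length. Twisting an ideal triangulation of $V_i$ many times about $a_U$ gives a pleated surface in which $a_U$ has controlled length. Do the same for $a_{U'}$.

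We use the sweepout construction of Futer and Schleimer [12]. It joins these two pleated surfaces by a continuous family of simplicial hyperbolic surfaces. Fix a puncture of $V_i$, and take the shortest essential arcs from that puncture to itself. This gives a sequence of arcs in which consecutive arcs are disjoint, and each has length at most a computable constant $c$ outside the maximal cusp. By the collar lemma, the first and last arcs meet $a_U$ and $a_{U'}$, respectively, a controlled number of times. So the number of distinct arcs in the sequence that cross both $a_U$ and $a_{U'}$ tends computably to infinity with $d(V_i)$.

We claim that no two of these arcs are homotopic in $Y$, keeping their ends in the cusp. Otherwise two distinct lifts of $V_i$ would join the same pair of horoballs, along lifts of the two arcs. The parabolics $g$ and $h$ of slope $\partial V_i$ at these horoballs stabilise both lifts, and hence every lift of a component of $V$ between them. So $\langle g,h\rangle$ is carried by the window of $U$ or of $U'$. The axes of $g^nh^{-n}$ converge to the lifted arc. Therefore that arc does not cross $a_U$, or does not cross $a_{U'}$. This proves the claim.

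Normalise the maximal horoball to have height one. Our arcs give distinct orbits of horoballs of Euclidean diameter at least $e^{-c}$, whose centres are at least $e^{-c}$ apart. So the area of the cusp tends computably to infinity with $d(V_i)$. The slope of $\partial V_i$ has length at most $6|\chi(V_i)|$, and (iii) follows. $\square$

## 4. Long Dehn fillings

We use the following form of the theorem of Hodgson and Kerckhoff [15]; see [11, Corollary 6.13].

**Theorem 4.1.** *Fill $n$ cusps of a hyperbolic 3-manifold along slopes of normalised length at least $\ell$, where $\ell^2/n\geq64$. The result is hyperbolic, and the cores are geodesics of total length at most $2\pi/(\ell^2/n-29)$.*

Let $Z$ be an irreducible link exterior with a non-empty incompressible cutting surface $V$. A *drilling* of $(Z,V)$ is a link in $Z-V$. Its *block* is obtained by cutting its exterior along $V$. The meridians of the drilling are not part of the data of the block.

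**Proposition 4.2.** *Suppose that some drilling has bounded block, and let $\ell$ be a large bounded number. Then there is a drilling with no more components, with bounded block, and with base curves a bounded distance from the original ones, that satisfies one of the following.*

(a) *Its block has a full side.*

(b) *Some $d(V_i)$ is bounded.*

(c) *Each component of $V$ lies, apart from peripheral annuli, in a hyperbolic JSJ piece of the exterior of the drilling. Let $P$ be the union of these pieces. The boundary slopes of $V\cap P$ have normalised length at most $1/\ell$. Each torus of $\partial P$ either is incompressible in $Z$, or surrounds a component of the drilling whose meridian has normalised length at least $\ell$. Moreover, the block of $(Z,V)$ has no full side.*

*The new drilling is obtained by deleting components, and by replacing the components inside a solid torus bounded by a JSJ torus with the core of that solid torus.*

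*Proof.* We induct on the number of components. Let $Y$ be the exterior of the drilling and let $B$ be its block. A reducing sphere in $B$ bounds a ball in $Z$. Deleting the components inside it replaces $B$ by a connected summand, which is bounded. So assume that $Y$ is irreducible. Assume also that no side of $B$ is full.

Put $V$ in minimal position with the JSJ tori of $Y$. A non-peripheral intersection curve on $V_i$ lies in the window on both sides, which gives (b). So we may assume that each $V_i$ lies in one JSJ piece, apart from peripheral annuli. This piece is hyperbolic, since a horizontal surface in a Seifert piece would have a full side.

The block of $P$ is computable from $B$. To find it, remove from $B$ the characteristic submanifold for tori and for annuli with boundary in $\partial Y$, and keep the components that carry the sides. Its sides are not full.

Suppose that a torus of $\partial P$ compresses in the closure of $Z-P$. Since $Z$ is irreducible, the torus bounds a solid torus on the side away from $P$. This solid torus misses $V$. Indeed, it contains no non-annular piece of $V$, and a peripheral annulus entering it would have to return through $P$, which has no essential annuli. Replace the part of the drilling inside it by its core. This does not increase the number of components, and the block remains bounded.

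Now consider a torus $T\subset\partial P$ surrounding a component of the drilling, with meridian $s$. We also consider the double of the block of $P$ along its sides.

- Suppose that no essential annulus joins $T$ to a side. Then $T$ lies in a hyperbolic piece of the double. By Proposition 3.1(i), either $s$ is bounded, or it has normalised length at least $\ell$ both in $P$ and in that piece.

- Suppose that an essential annulus joins a slope $\lambda$ on $T$ to a side. Then $T$ lies in a Seifert piece of the double, with fibre $\lambda$. By Proposition 3.1(ii), either $\Delta(s,\lambda)$ is bounded, or $L(s)\geq\ell$ and $\Delta(s,\lambda)\geq2$. In the first case, change the identification with the model by twisting along the annulus, so that $s$ becomes bounded. On the side, this is a power of a Dehn twist about a known curve. It therefore moves the base curve a bounded distance, whatever the power.

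If some meridian is bounded, delete that component. The new block is bounded, and we apply induction.

Otherwise, by Theorem 4.1, the components of $P$ remain hyperbolic when the meridians are filled. So the other tori of $\partial P$ are incompressible in $Z$. By Proposition 3.1(iii), either (b) holds or the slopes of $V\cap P$ are as required.

Finally, a side is full exactly when, apart from peripheral annuli, it is horizontal in a Seifert piece of the double. Our fillings keep the hyperbolic pieces of the double hyperbolic, and add exceptional fibres to its Seifert pieces. They preserve its JSJ decomposition and so create no full side. Neither does attaching the rest of $Z$, which is glued on along incompressible tori. $\square$

We always take $\ell$ large enough for the next statement.

**Corollary 4.3.** *Suppose that (c) holds. Let $Z^*$ be obtained from $Z$ by filling some of the tori that meet $V$, along slopes other than those of $\partial V$. Then $Z^*$ has incompressible boundary, and each component of $P$ gives a hyperbolic JSJ piece of $Z^*$ by Dehn filling. Furthermore, $Z^*\notin\mathcal M$.*

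*Proof.* A filled torus that is not in $P$ is joined to a torus $T'\subset\partial P$ by an annulus of $V$. So it lies in a Seifert piece, or a copy of $T^2\times I$, that contains $T'$ and has fibre $\partial V$. After the filling, this piece is still Seifert fibred. Either it has incompressible boundary, or it is a solid torus bounded by $T'$ whose meridian is not the fibre.

By (3.1), every slope along which $P$ is filled has normalised length at least $\ell$. The number of these slopes is at most $|\partial V|$ plus the number of components of the original drilling. So Theorem 4.1 applies, and gives the first two conclusions. Each resulting piece has a very short geodesic or, if it was not filled at all, a slope of normalised length at most $1/\ell$. For computably large $\ell$, no member of $\mathcal M$ has such a piece. $\square$

We also need a version with no cutting surface.

**Proposition 4.4.** *Let $Y$ be a given irreducible link exterior, with a slope $m$ on a boundary torus $T_K$. Let $T_1,\dots,T_n$ be other boundary tori, where $n\geq1$. Suppose that no incompressible annulus joins a $T_i$ to a different boundary torus, except possibly to a slope on $T_K$ other than $m$. Then one can compute finite sets $S_i$ of slopes on $T_i$ with the following property. If $s_i\notin S_i$ for all $i$, and $Y^*=Y(s_1,\dots,s_n)$ is a link exterior with meridian $m$, then $Y^*$ has incompressible boundary and $Y^*\notin\mathcal M$.*

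*Proof.* On each boundary torus of each Seifert piece of $Y$, choose a slope $e$ meeting the fibre $f$ once. A slope $ae+bf$ with $a\neq0$ has *order* $|a|$ and *height* $|b/a|$. We use two elementary facts.

1. On a JSJ torus between two Seifert pieces, a slope of large height on one side has large order and controlled height on the other. This is because the two fibres differ.

2. Suppose that filling some boundary tori of a piece gives a solid torus. Then the numbers $b/a$, summed over the filling slopes and the resulting meridian, give a constant. If the result is $T^2\times I$, the same holds with the meridian replaced by a slope measured at both ends.

Here and below, "large" means larger than any threshold computed in advance. Only finitely many thresholds are needed. We choose the $S_i$ so that each $s_i$ in a hyperbolic piece is long, and each $s_i$ in a Seifert piece differs from the fibre and has large order or large height.

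Fill the tori $T_i$. Whenever a Seifert piece becomes a solid torus, regard that solid torus as a filling of the neighbouring piece, and continue.

We claim that the meridian of each such solid torus has large height in the piece that has just collapsed. Inductively, by (1), the earlier solid tori fill this piece along slopes of large order and controlled height. The base orbifold has at least three cone points and boundary circles in total, so some filling slope has order one. This must be some $s_i$, which then has large height. By hypothesis, the piece contains no other $T_j$. So (2) proves the claim.

In particular, $Y^*$ is not a solid torus. Otherwise its meridian would have large height in the last piece, where $m$ is not the fibre, and so it could not meet $m$ exactly once. Thus the process ends with pieces that have incompressible boundary.

Suppose that $Y^*\in\mathcal M$. No hyperbolic piece has been filled, since it would contain a very short geodesic. No Seifert piece has been filled with large order, since it would contain an exceptional fibre of large order. Hence no piece has collapsed, and each $s_i$ lies in a Seifert piece and has large height.

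On a boundary torus of a Seifert piece, call the fibre *preferred*. On a boundary torus of a hyperbolic piece, call a slope preferred if it is no longer than the second shortest. On the outside of $T_K$, call $m$ preferred. In members of $\mathcal M$, the preferred slopes on the two sides of a JSJ torus, or of $T_K$, have bounded intersection number.

Consider a maximal chain of pieces that have become copies of $T^2\times I$. Choose a preferred slope beyond one end that is not the first fibre. By (1) and (2), it has large height at the other end. It therefore has large intersection number with a preferred slope beyond that end. So there is no such chain, and the JSJ tori of $Y^*$ are those of $Y$.

Now take the piece containing $T_1$. Its other boundary tori are JSJ tori or $T_K$. Fill each along a slope that is preferred from the outside and is not the fibre. With $T_1$ filled along $s_1$, the result has large Euler number. Only finitely many Euler numbers arise in this way from $\mathcal M$, which is a contradiction. $\square$

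## 5. Annuli before and after a crossing change

We use sutured manifolds as in [30]. Such a manifold is *taut* if it is irreducible and the surfaces $R_\pm$ are incompressible and norm-minimising relative to their boundary. Let $N[b]$ denote the result of attaching a 2-handle to $N$ along $b$. The following is due to Taylor [33], in the form given in [34, Theorem 2.1]. It is an analogue for 2-handles of an inequality of Lackenby [21].

**Theorem 5.1.** *Let $(N,\gamma)$ be a taut sutured manifold with a genus two boundary component $\Sigma$ that contains exactly three sutures, all non-separating. Let $b$ be one of them, and let $\beta$ be the co-core of the 2-handle in $N[b]$. Let $Q$ be a properly embedded orientable surface in $N$ that meets $b$ and meets $\gamma\cap\Sigma$ minimally. Suppose that no component of $Q$ is a sphere, or a disc disjoint from $\gamma$. Then one of the following holds.*

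(i) *$Q$ has a compression disc, or a boundary compression disc whose arc in $\partial N$ lies in $b$.*

(ii) *$N[b]$ has a lens space summand.*

(iii) *$(N[b],\gamma-b)$ is taut. Each non-zero class in $H_2(N[b],\partial N[b])$ is represented, up to sign, by a conditioned surface that begins a taut hierarchy and off which $\beta$ can be properly isotoped.*

(iv) $-2\chi(Q)+|Q\cap\gamma|\geq2|Q\cap b|$.

We need two properties of the surface in (iii). It minimises the norm among homologous surfaces with the same boundary [30], and it crosses each suture with constant sign.

Let $Y$ be as in Lemma 2.1, with $m,\mu,\sigma,\phi$ defined as before. We also allow $Y$ to have been cut along a surface disjoint from $T_K\cup T_C\cup D$. Removing a neighbourhood of $T_K\cup T_C\cup D$ gives a manifold $N$ with a genus two boundary component $\Sigma$.

There are curves $b_\mu$ and $b_\sigma$ on $\Sigma$, meeting minimally in four points, such that $Y(\mu)=N[b_\mu]$ and $Y(\sigma)=N[b_\sigma]$. They are the slopes of the two rational tangles in the crossing change. Both miss the meridians $m_1$ and $m_2$ of the two arcs into which $D$ cuts the knot. Let $\{\nu,\nu'\}=\{\mu,\sigma\}$. The curves $m_1,m_2,b_\nu$ are homologically non-trivial in $N$ and cut $\Sigma$ into two pairs of pants.

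**Lemma 5.2.** *Suppose that $N$ has a taut sutured structure with sutures $m_1,m_2,b_\nu$ on $\Sigma$, and that (iii) fails for $b=b_\nu$. Let $A\subset Y(\nu')$ be either a reducing sphere, or an incompressible annulus that misses $T_K$ and the sutures outside $\Sigma$, and on which $\phi$ vanishes. Then $N$ contains, respectively, a reducing sphere for $Y(\nu')$ or an annulus with boundary $\partial A$.*

*Proof.* Among such spheres or annuli, choose $A$ to meet the 2-handle in the least number $q$ of core discs. Suppose that $q>0$ and put $Q=A\cap N$. Then

$$-2\chi(Q)+|Q\cap\gamma|=-2\chi(A)+2q+4q\leq6q<8q=2|Q\cap b|.$$

So (iv) fails. So does (ii), since $N[b]$ embeds in $S^3$. Thus (i) holds.

A compression disc allows us to reduce $q$ by surgery. A boundary compression along an arc between two adjacent copies of $b_{\nu'}$ reduces $q$ by an isotopy. Any other arc of $b-\partial Q$ joins an outermost copy of $b_{\nu'}$ to itself and separates $m_1$ from $m_2$. A boundary compression along it shows that some curve on $A$ is homotopic to $m$. This is impossible, because $\phi$ vanishes on $A$ and $\phi(m)=\pm1$. $\square$

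Now suppose that $Y$ has not been cut. Call a boundary torus *isolated* if no incompressible annulus in $Y$ joins it to a different boundary torus. Call $\nu$ *degenerate* if $Y(\nu)$ is reducible, or contains an incompressible annulus $A$ such that:

- $A$ joins an isolated torus to a different boundary torus;
- $A$ misses $T_K$, and $\phi$ vanishes on $A$.

**Proposition 5.3.** *The slopes $\mu$ and $\sigma$ are not both degenerate.*

*Proof.* Give $N$ just the sutures $m_1,m_2,b_\mu$. It is taut, because a surface with three boundary curves and no disc components has norm at least one.

Suppose that $\mu$ is degenerate. We claim that (iii) fails. This is clear if $Y(\mu)$ is reducible. Otherwise, let $A$ be the annulus and $T$ the isolated torus, and suppose that (iii) gives a surface $S$ in the class $\pm[A]$. Adding boundary parallel annuli and tori to $A$ shows that $S$ has norm zero. So $S$ consists of annuli and tori.

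Its boundary on $T$ is homologous to that of $\pm A$. An annulus with both ends on $T$ separates, and contributes nothing to this class. So some annulus of $S$ runs from $T$, with the slope of $\partial A$, to a different torus. Since $S$ has algebraic intersection zero with each suture, its boundary on $T_K$ is meridional. As $\phi$ vanishes on our annulus, the annulus does not end on $T_K$. It can be isotoped off $\beta$, and then lies in $Y$. This contradicts the isolation of $T$, and proves the claim.

If $\sigma$ were also degenerate, Lemma 5.2 would give a reducing sphere in $Y$, or an annulus in $Y$ from an isolated torus to a different one. Neither exists. $\square$

## 6. Product regions in the two fillings

We return to $X$, $M$ and $F$ from Section 2. A *system* is a link $\Lambda\subset X-D$, together with a cutting surface $V$ in its exterior that misses $D$, such that:

(S1) each component of $\Lambda$ is homotopically non-trivial in $M$, and $\phi$ vanishes on it;

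(S2) the inclusion of each component of $V$ into $M$ is homotopic to an orientation-preserving embedding onto a $\pi_1$-injective subsurface of $F$.

The *block* of the system is the exterior of $\Lambda$ cut along $V$. By (S1), the exterior of any sublink of $\Lambda$ is irreducible, both in $X$ and in $M$. By (S2), $V$ is $\pi_1$-injective in $M$ and $\phi$ vanishes on it. In particular, no boundary slope of $V$ is $\mu$ or a meridian of $\Lambda$. Also $V$ misses $T_K$, since a boundary curve there would be disjoint from $D$ and hence meridional.

**Lemma 6.1.** *Let $V'$ be a union of components of $V$. Let $S$ be an oriented singular surface in $M$, without spheres or discs, whose boundary is $n$ copies of $\partial V'$. Then $|\chi(S)|\geq n|\chi(V')|$.*

*Proof.* For each component of $V'$, attach to $S$ $n$ copies of the complement in $F$ of the subsurface given by (S2). The result represents $n|V'|[F]$, since a class in $H_2(M,\partial M)$ is determined by its boundary. The singular and embedded Thurston norms agree [13, Corollary 6.18], and $F$ is norm-minimising. The inequality follows. $\square$

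Hence no component of $V$ is the horizontal boundary of a twisted $I$-bundle in $M$, since the vertical boundary would violate Lemma 6.1.

Let $Z$ be the exterior in $X$ of those components of $\Lambda$ whose boundary tori meet $V$. The other components form a drilling of $(Z,V)$.

**Proposition 6.2.** *Suppose that $V$ is non-empty and misses $T_C$, that $Z$ is hyperbolic, and that the block $B$ of $(Z,V)$ has no full side. Then one of the following holds.*

(A) *$Z(\sigma)$ is irreducible, $V$ is incompressible in it, and $B(\sigma)$ has no full side.*

(B) *There is a side $U^*$ such that every full side of $B(\mu)$ is parallel to a proper subsurface of $U^*$.*

*Proof.* **Step 1: the case where $B(\sigma)$ is not taut.** Put the positive sides of $B$ in $R_+$ and the negative sides in $R_-$. Give each annulus of $\partial Z\cap B$ one suture if the adjacent sides have opposite signs, and two otherwise. Form $N$ from $B$ as in Section 5, with sutures $m_1,m_2,b_\sigma$ on $\Sigma$. There are two ways of assigning signs to the pairs of pants in $\Sigma$.

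At least one choice makes $N$ taut. Irreducibility and incompressibility are clear, and $R_+$ and $R_-$ both have norm $|\chi(V)|+1$. If they are not norm-minimising then, by parity, there is a competing surface of norm at most $|\chi(V)|-1$. If this happens for both choices, glue the two competitors along their curves in $\Sigma$. After adding annuli, we get a singular surface with boundary $2\partial V$ and norm at most $2|\chi(V)|-2$. This contradicts Lemma 6.1.

Suppose that $B(\sigma)$ is not taut and that $U$ is a full side of $B(\mu)$. Take the vertical annulus over a curve in $U$ that is not in the window of $B$. By Lemma 5.2, an annulus with the same boundary lies in $B$, which is a contradiction. So $B(\mu)$ has no full side, and (B) holds vacuously.

We may therefore assume that $B(\sigma)$ is taut and that (A) fails. Then $B(\sigma)$ has a full side. By tautness, its $I$-bundle is a product $\Pi'$. Let $U^*$ be the side containing the other end of $\Pi'$. Let $\Pi\subset B(\mu)$ be the product associated with any full side. We must show that its other end is a proper subsurface of $U^*$.

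No end of $\Pi$ or $\Pi'$ lies in the window of $B$. Otherwise, by uniqueness of the characteristic submanifold of the filling, that product would already be present in $B$, and $B$ would have a full side. So each end contains infinitely many curves outside the window of $B$.

**Step 2: an obstruction.** We prove the following statement.

$(\dagger)$ *There do not exist vertical annuli $A\subset\Pi$ and $A'\subset\Pi'$, each with a boundary curve outside the window of $B$, such that any two of the four boundary curves are equal or lie on different sides.*

Suppose that they exist. Take a collar $V\times[-2,2]$. Drill out the boundary curves of $A$ and $A'$, placed at levels $\pm1$ according to their sides. In each component of $V\times\{0\}$, also drill out a curve $u$ that essentially crosses the curves already chosen in that component. The resulting manifold is irreducible.

Let $v$ be a boundary curve outside the window, say at level $1$. We check that its torus is isolated. Take an incompressible annulus from this torus to another, meeting $V\times\{\pm2\}$ minimally. Its slope at $v$ is not meridional, by homology and the incompressibility of $\partial Z$. So it gives a homotopy of a non-zero power of $v$. It cannot pass to the other side of level $0$, because $v$ crosses $u$. It must therefore leave the collar at level $2$. Its next piece is an essential annulus in $B$ that starts at $v$. This contradicts the choice of $v$.

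So $A$ and $A'$ make both $\mu$ and $\sigma$ degenerate, contrary to Proposition 5.3. This proves $(\dagger)$.

By $(\dagger)$, the products $\Pi$ and $\Pi'$ meet a common side. Suppose that they meet exactly one. If one of their two ends there is the whole side, choose $A$ and $A'$ to start at the same curve in the smaller end. This contradicts $(\dagger)$. So both ends are proper subsurfaces, the common side is $U^*$, and we are done.

Suppose that they meet two common sides. Either we have the required conclusion or, comparing the topological types of the ends, all four ends are whole sides. It remains to exclude this last case.

**Step 3: two products with the same ends.** The vertical boundary of $\Pi$ consists of annuli properly embedded in $Z(\mu)$. Suppose that one of them joins distinct tori of $\partial Z$. Drill out curves for $\Pi'$ alone, as in Step 2, choosing them all to be loxodromic in $Z$. Since $Z$ is hyperbolic, its own boundary tori remain isolated. Both slopes are then degenerate, which is a contradiction.

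So each vertical boundary annulus $A$ of $\Pi$ has both ends on one torus. Filling $T_K$ along $m$ turns $B(\mu)$ and $B(\sigma)$ into the same manifold $\hat B$, in which the knot has been forgotten. We claim that these annuli are incompressible in $\hat B$.

If not, some $A$ has a compression disc outside $\Pi$. The union of $A$ with an annulus in $\partial Z$ is a torus $T$ that separates this disc from $\Pi$. The disc meets $K_0$, since $A$ is incompressible in $M$. So $T$ bounds a solid torus $W\subset S^3$ that contains $K_0$ and has the core of $A$ as meridian. As $\phi$ vanishes on $A$, the winding number of $K_0$ in $W$ is zero. Hence $\phi$ vanishes on $M-W$.

The torus $T$ is incompressible in $M$, since the meridian of $W$ is non-trivial in $\pi_1M$ and $M-W$ contains $\Pi$. By additivity of the Thurston norm, $F$ can be isotoped to meet $M-W$ in annuli. Consequently, $\pi_1F$ meets each conjugate of $\pi_1(M-W)$ in an abelian group. But the non-abelian group $\pi_1\Pi$ lies in $\pi_1(M-W)$, and by (S2) it is conjugate into $\pi_1F$. This proves the claim.

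It follows that two non-peripheral loops in $\Pi$ that are homotopic in $\hat B$ are homotopic in $\Pi$. Take a curve, outside the window of $B$, in one common end of $\Pi$ and $\Pi'$. The two products carry it to curves in the other end that are homotopic in $\hat B$, and hence isotopic. This contradicts $(\dagger)$. $\square$

## 7. Bounding the hyperbolic piece

There is a system with bounded block. Let $H$ be a regular neighbourhood of $F\cup D\cup T_K\cup T_C$ in $X$. Its frontier consists of two copies of $F$, joined along a curve parallel to $\partial F\cap T_K$ in $M$. Take $\Lambda$ to be this curve, and take $V$ to be the two copies. The block consists of $H$ and of $M$ cut along $F$. The first depends only on the topological type of the surface $F$ with its arc $F\cap D$. The second is bounded by Lemma 2.3.

Here and below, we delete any component of $V$ that is a pair of pants. The block remains bounded, since regluing two pairs of pants has only finitely many possible outcomes.

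The *complexity* of a connected surface of genus $g$ with $k$ boundary curves is $3g+k$.

**Proposition 7.1.** *Suppose that $X$ has a system with bounded block and $V\neq\emptyset$. Then it has a system with bounded block in which a component of $V$ has been deleted, or replaced by components of lower complexity.*

*Proof.* Apply Proposition 4.2 to $(Z,V)$. The modified link still gives a system. Indeed, a solid torus in $X$ bounded by a JSJ torus misses $D$, by Lemma 2.1. It contains a component of the old link, so its core satisfies (S1). We consider the three outcomes.

**Case (a): a side $U$ of a component $V_1$ is full.** By Lemma 6.1, $U$ is one end of a product $\Pi$.

The other end does not lie on $V_1$. If it did, $\Pi$ would close up to a surface bundle with fibre $V_1$. The boundary tori of this bundle contain homotopically non-trivial curves. As $X$ is hyperbolic, each would cut off a solid torus or a collar of $\partial X$. So $H_1(X)$ would be cyclic modulo the image of $H_1(V_1)$. But the linking numbers with $K_0$ and $C$ give a surjection $H_1(X)\to\mathbb Z^2$ that vanishes on $V_1$.

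Delete $V_1$. Then $\Pi$ becomes a collar on the opposite side of $V_1$. The new block depends on the gluing along $V_1$ only through the matching of its boundary curves. So it is bounded.

**Case (b): some $d(V_1)$ is bounded.** Join the two base curves by a path $c_0,\dots,c_k$ of bounded length in the curve graph. Take $k+1$ parallel copies of $V_1$. Add to $\Lambda$ the curve $c_j$ in the $j$th copy, and replace $V_1$ by the copies cut along these curves. The new components have lower complexity, and (S1) and (S2) hold.

The new block consists of the old one, with two base curves marked, and $k$ copies of $V_1\times I$. Each copy has two marked curves that meet at most twice in projection. So the new block is bounded.

**Case (c).** We will reduce to case (b). By Corollary 4.3, $P$ gives a union of JSJ pieces of $X$ by Dehn filling. So $P$ is itself the exterior of a link in $X$, after an isotopy. By Lemma 2.1 again, this link and $V\cap P$ form a system with bounded block, and we pass to it.

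Now $Z$ is hyperbolic, and the block of $(Z,V)$ has no full side. Also $V$ misses $T_C$, since otherwise Corollary 4.3 would give $M\notin\mathcal M$. So Proposition 6.2 applies.

For $\nu=\mu$ or $\sigma$, the components of $\Lambda$ lying in $Z$, together with the core of the filling of $T_C$, form a link in $Z(\nu)-V$. Its block is the bounded block of our system.

Suppose that (A) holds, and apply Proposition 4.2 to $Z(\sigma)$. Outcome (a) is excluded, because a full side would persist in $B(\sigma)$. Outcome (c) is excluded by Corollary 4.3 and (2.1), applied to $X(\sigma)$. So some $d(V_i)$ is bounded.

Suppose that (B) holds, and apply Proposition 4.2 to $Z(\mu)$. Outcome (c) is excluded in the same way, and (b) is what we want. In outcome (a), a side of some component $V_1$ is parallel to a proper subsurface $S$ of $U^*$.

We then modify $(Z(\mu),V)$, solely in order to estimate distances. Delete $V_1$. Refill those components of $\Lambda$ whose tori no longer meet the cutting surface, and add them to the drilling. The new ambient manifold is irreducible and the new surface is incompressible, by (S1) and (S2). As in case (a), the block of the new drilling is bounded. As base curve in $U^*$ we use a non-peripheral curve of $\partial S$, and we keep the other base curves. So the remaining distances change by a bounded amount.

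We check that (B) persists, with the same side $U^*$. The surface $V_1$ lies in a neighbourhood of $S$ and of annuli starting at $\partial S$. Each refilled solid torus is joined to $\partial S$ by one of these annuli.

- A product in the new block with neither end in $U^*$ can be isotoped off all of these. So it was present before, and by (B) neither of its ends is a whole side.

- If $U^*$ became full, the sub-product over $S$ could be isotoped off the refilled solid tori, so as to contain $V_1$ as a level. The opposite side of $V_1$ would then have been parallel into a side other than $U^*$, contrary to (B).

Thus every full side of the new block is again parallel to a proper subsurface of $U^*$, and we may repeat the argument. The component containing $U^*$ is never deleted, because each deleted component has smaller complexity. So we eventually reach outcome (b).

Hence some component of our system has bounded distance, and we proceed as in case (b). $\square$

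Each application of Proposition 7.1 passes from one model to finitely many, and decreases the multiset of complexities. The resulting tree of models is finitely branching and has no infinite branch, so it is finite. Therefore $X$ has a system with $V=\emptyset$ and bounded block.

**Proposition 7.2.** *The manifold $X$ is bounded.*

*Proof.* We have a link $\Lambda\subset X-D$ that satisfies (S1) and has bounded exterior. We induct on $|\Lambda|$. Whenever a meridian of $\Lambda$ is bounded, we delete that component.

Let $P$ be the hyperbolic piece given by Lemma 2.1. As before, replace the part of $\Lambda$ in each solid torus bounded by a component of $\partial P$ with the core. Either one of the resulting meridians is bounded, or they are all long. In the latter case, Theorem 4.1 shows that $P$ fills to a JSJ piece of $X$, and hence to $X$. So we may assume that $P$ is the exterior of $\Lambda$. If $\Lambda$ is empty, we are done.

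Otherwise, the pair of pants $D\subset P$ is bounded, and hence so are $m$ and the longitude of $C$. The slope $\mu$ is bounded too. For if it were long, Theorem 4.1 would give $M$ a very short geodesic. Hence $\sigma$ is bounded.

Every boundary torus of $P$ is isolated. By Proposition 5.3, some $\nu\in\{\mu,\sigma\}$ is not degenerate. Since $\phi$ vanishes on the tori around $\Lambda$, none of them is joined to $m$ by an annulus. So $P(\nu)$ satisfies the hypotheses of Proposition 4.4. Filling it along the meridians of $\Lambda$ gives $X(\nu)$. By (2.1), one of these meridians lies in the finite set provided by that proposition. This completes the induction. $\square$

## 8. The algorithm

*Proof of Theorems 1.1 and 1.2.* It remains to reattach the companions. Since $X$ is bounded, so are $D$, $m$, $\mu$ and $\sigma$, as in the last proof. The class $\phi$ is bounded, because its Thurston norm in the hyperbolic manifold $X$ is at most $|\chi(F)|$. The companions are bounded, because they are cut off by incompressible tori in the exterior of $K$.

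Consider the torus $T$ along which a companion is attached. The meridian of the companion is glued to the slope $\lambda$ on $T$ that is null-homologous in $X(\mu,m)$. So the gluing is known up to finitely many choices and a power of the Dehn twist about $\lambda$. The class $\phi$ vanishes on the longitude of the companion. If $\phi(\lambda)\neq0$, this determines the power.

On each remaining torus, drill out a curve of slope $\lambda$ from the exterior of $K\cup C$. The result $Y$ does not depend on the unknown powers, so it is bounded. It is irreducible, and $\phi$ vanishes on the new boundary tori. Each new torus lies in a Seifert piece between $X$ and a companion. This piece contains no other component of $\partial Y$, so the torus is isolated.

As in Proposition 7.2, Propositions 5.3 and 4.4 and statement (2.1) show that one of the unknown meridians is bounded. Fill it and repeat. Thus the exterior of $K\cup C$ is bounded, together with the slopes $m$, $\mu$ and $\sigma$. This proves the finiteness in Theorem 1.2.

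The algorithm is as follows.

1. List all ways of removing a common connected summand from $K$ and $K'$, including the trivial one. Carry out steps 2 and 3 for each resulting pair, in both orders.

2. List the meridians of incompressible tori, as in Proposition 2.2.

3. Compute $\mathcal M$ and the pairs $(M,F)$. Starting from the initial blocks, apply Propositions 7.1 and 7.2 to obtain finitely many candidates for $X$. Reattach the companions as above.

4. Restore the common summands and add the nugatory crossing circle. Allow both orientations of each candidate exterior.

5. For each candidate, test whether filling along $m$ and $\mu$ gives $S^3$. Then test whether $C$ bounds a crossing disc, with $\sigma$ a $\pm1$ surgery slope. By Lemma 2.1, this is a search through finitely many pairs of pants and Seifert fibre slopes. Finally, test whether the two knots are $K$ and $K'$.

Every crossing change from $K$ to $K'$ is equivalent to one that passes these tests. In particular, the knots differ by a crossing change exactly when some candidate passes. $\square$

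*Proof of Corollary 1.3.* Apply Theorem 1.2 with $K'=K$. Discard the nugatory changes, and test the others for preservation of the oriented knot type. $\square$
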